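# Bulk universality for non-Hermitian random band matrices in dimensions $d\ge2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study non-Hermitian matrices with independent complex Gaussian entries, indexed by a torus of side $L$ in dimension $d\ge2$ and supported in a band of width $W\ge L^\tau$. For every $\tau>0$, we prove that all correlation functions at a fixed bulk point converge to those of the Ginibre ensemble. We also prove complete delocalization of the bulk eigenvectors, a least singular value bound at the scale $1/N$, and a local circular law.

## 1 Introduction

The bulk eigenvalues of a large matrix with i.i.d. entries look locally like those of a Gaussian matrix. Tao and Vu [TV] proved this when four moments match. The matching condition was removed by Maltsev and Osman [MO] for complex entries, and by Osman [O1] and Dubova and Yang [DY1] for real entries. See [O2] for sparse matrices. These later proofs consist of:

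- resolvent estimates for the Hermitization;
- universality after adding a small Ginibre component;
- removal of that component.

All of these models are mean-field, and one would like to know whether Ginibre statistics survive when the matrix only couples nearby sites of a lattice. For Hermitian band matrices, delocalization and universality were proved for $W\ge L^{1/2+\tau}$ in $d=1$ [YY], and for $W\ge L^\tau$ in $d=2$ [DYYY1] and $d\ge3$ [DYYY2].

Much less is known in the non-Hermitian case, where even the global circular law is delicate [JJLO, H1]. Shcherbina and Shcherbina [SS] found a transition at $W\asymp\sqrt N$ for correlations of characteristic polynomials in one dimension. Han [H2] studies Poisson and Ginibre statistics for Gaussian block band matrices. These are the closest predecessors of this paper. We know of no earlier proof of Ginibre statistics on a $d$-dimensional torus with arbitrarily small $\tau$.

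We now describe the model. Fix $d\ge2$, $\tau\in(0,1)$ and $C_0\ge1$. Let $N=L^d$ and $L^\tau\le W\le L/2$, and let $|x|$ be the sup-distance to $0$ in $\mathbb Z_L^d$. Let $s$ be an even probability vector with
$$C_0^{-1}W^{-d}\mathbf 1_{|x|\le W}\le s(x)\le C_0W^{-d}\mathbf 1_{|x|\le C_0W}.$$
The matrix $X$ has independent, centred, circular complex Gaussian entries with $\mathbb E|X_{xy}|^2=S_{xy}:=s(x-y)$. Its eigenvalues are $\lambda_1,\dots,\lambda_N$. Set
$$\rho^{(n)}_{\rm GinUE}(\zeta_1,\dots,\zeta_n)=\det\Big[\tfrac1\pi e^{\zeta_i\bar\zeta_j-(|\zeta_i|^2+|\zeta_j|^2)/2}\Big]_{i,j=1}^n .$$

**Theorem 1.** *Fix $|z|<1$, $n\ge1$ and $O\in C_c^\infty(\mathbb C^n)$. As $N\to\infty$,*
$$\mathbb E\sum_{i_1,\dots,i_n\ \rm distinct}O\big(\sqrt N(\lambda_{i_1}-z),\dots,\sqrt N(\lambda_{i_n}-z)\big)\longrightarrow\int_{\mathbb C^n}O\,\rho^{(n)}_{\rm GinUE}.$$

We say that an event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$.

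**Theorem 2.** *Fix $\kappa,\epsilon,D>0$, and let $|z|\le1-\kappa$.*

*(i) W.o.p., every unit left or right eigenvector $\psi$ whose eigenvalue has modulus at most $1-\kappa$ satisfies $\|\psi\|_\infty^2\le N^{-1+\epsilon}$.*

*(ii) For large $N$ and all $r>0$, $\ \mathbb P\big(s_{\min}(X-z)\le r/N\big)\le N^\epsilon r^2+N^{-D}$.*

*(iii) For $0<b<1/2$ and $f\in C_c^\infty(\mathbb C)$ there is $c>0$ such that, w.o.p.,*
$$\Big|N^{2b-1}\sum_if\big(N^b(\lambda_i-z)\big)-\frac1\pi\int f\Big|\le N^{-c}.$$

We first prove Theorem 1 in the presence of a tiny mean-field component. Let $\Gamma$ be an independent complex Ginibre matrix with entries of variance $1/N$, and put $X^\theta=\sqrt{1-\theta}\,X+\sqrt\theta\,\Gamma$.

**Theorem 3.** *For small enough $\nu>0$, the conclusion of Theorem 1 holds for $X^\theta$ with $\theta=\lfloor N^\nu\rfloor^6/N$.*

The following objects appear throughout.

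- Let $Y=X^\theta-z$, with singular values $s_1\le\dots\le s_N$. Set
$$g=\eta(Y^*Y+\eta^2)^{-1},\qquad h=\eta(YY^*+\eta^2)^{-1},\qquad R=(Y^*Y+\eta^2)^{-1}Y^*.$$
Note that $RR^*\le g/\eta$ and $R^*R\le h/\eta$.
- The Hermitization and its resolvent are
$$H=\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix},\qquad G=(H-i\eta)^{-1}=\begin{pmatrix}ih&R^*\\R&ig\end{pmatrix}.$$
- Let $m>0$ solve $m^{-1}=m+\eta+|z|^2/(m+\eta)$. Set $u=m/(m+\eta)$ and $M=\begin{pmatrix}im&-zu\\-\bar zu&im\end{pmatrix}$. In the bulk, for $\eta\le1$, we have $m\asymp1$ and $m=\sqrt{1-|z|^2}+O(\eta)$.
- Let $\Phi(z,\eta)=\log\det(Y^*Y+\eta^2)$. Then $\Delta_z\Phi=4\operatorname{Tr}gh$.

Let us describe the two main difficulties.

The first is the local law for $G$. We use the Brownian flow with a moving spectral parameter [SW, DY2, YY]. As in the Hermitian work [LY], we close the estimates without long resolvent chains. We do so by tracking the Dirichlet form with conductances $|G_{\alpha\beta}|^2$. The Hermitization is chiral, so the self-consistent equation for the *diagonal* of $G$ has a soft mode $h_{xx}-g_{xx}$. This mode is known in physics from [GW] and is absent for Hermitian band matrices. Pathwise bounds on it lose powers of $L$. We write its source as the divergence of a quasi-local field and gain from independence. A cancellation of this central limit type was used for another purpose in [DYYY1].

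The second difficulty is that a mean-field component can be removed only if its variance is close to $1/N$. Osman's theorem [O2] reaches this scale, but it assumes bounds on long resolvent chains. We instead resample the smallest singular values and their singular vectors, and compare with the spherical ensemble. The component is then removed by quantum unique ergodicity, an idea from [XYYY].

We do not treat real or non-Gaussian entries, or the case $d=1$.

### 1.1 Notation

Constants may depend on all fixed parameters. We write $a\lesssim b$ for $|a|\le Cb$. We write $a\prec b$ if $|a|\le N^\epsilon b$ w.o.p. for every $\epsilon>0$. A quantity is *negligible* if it is $O(N^{-D})$ for every $D$. Matrix inequalities are in the sense of quadratic forms. Resolvents are polynomially Lipschitz in all parameters, so estimates that hold w.o.p. become simultaneous in $z$, $\eta$ and time by using a fine grid. We use this without comment.

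## 2 Resolvent estimates

Fix $\kappa>0$ and $\nu\in(0,\tau/2]$. In this section $|z|\le1-\kappa$ and $N^{-1+\nu}\le\eta\le1$, and
$$\text{either }\ \theta=0\quad\text{or}\quad\theta,\eta\le N^{-1+\tau/2}.\tag{2.1}$$
The next three propositions are the main technical results of the paper. They are proved in Appendices A and B.

**Proposition 4.** *W.o.p., $\max_{\alpha,\beta}|(G-M)_{\alpha\beta}|\le N^{-\nu/20}$.*

**Proposition 5.** *There is $c>0$ such that, w.o.p.,*
$$\operatorname{Tr}gh=N\big(1+O(\eta+N^{-c})\big),\qquad \operatorname{Tr}(gh)^2\le N^{2-c}.$$
*If $\eta\le\theta$ and $A=\sqrt{1-\theta}X-z$, then also $\operatorname{Tr}hAgA^*\lesssim N\theta$ w.o.p.*

**Proposition 6.** *Let $Q_x=\operatorname{diag}(S_{xy}-1/N)_y$. If $\eta\le N^{-1+\tau/40}$, then w.o.p. $\operatorname{Tr}(gQ_x)^2\le N^{-\tau/500}$ for all $x$.*

It is important that the last exponent does not depend on $\nu$.

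Since $\eta\operatorname{Tr}g$ increases with $\eta$, Proposition 4 gives
$$\eta\operatorname{Tr}g(\eta)\prec1\qquad\text{for }\eta\le1/N.\tag{2.2}$$

Next we describe the dependence on $z$ at the microscopic scale. Let $g_\zeta,h_\zeta$ denote $g,h$ at the point $z+\zeta/\sqrt N$. Define
$$V(\zeta)=(1-\zeta R/\sqrt N)^{-1}g^{1/2},\qquad B(\zeta)=-\zeta N^{-1/2}h^{1/2}V(\zeta).$$

**Lemma 7.** *Let $\eta\le N^{-1+\tau/40}$ and fix $r>0$. W.o.p. the following hold uniformly in $|\zeta|,|\zeta'|\le r$.*

*(a) The matrix $1-\zeta R/\sqrt N$ is invertible, $\|B(\zeta)\|+\|B'(0)\|=o(1)$, and $\|B(\zeta)-\zeta B'(0)\|_{\rm HS}=o(1)$.*

*(b) $\|g_{\zeta'}^{1/2}Q_xg_\zeta^{1/2}\|\le N^{-c_0}$ for all $x$, where $c_0>0$ depends only on $\tau$.*

*Proof.* Put $\xi=\zeta/\sqrt N$. Expanding both sides gives
$$(Y-\xi)^*(Y-\xi)+\eta^2=(1-\xi R)^*(Y^*Y+\eta^2)(1-\xi R)+|\xi|^2\eta h.$$
There is an analogous identity for $(Y-\xi)(Y-\xi)^*$. Let $\tilde V=h^{1/2}(1-\xi R)^{-1}$. Wherever $1-\xi R$ is invertible, we obtain
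$$g_\zeta=V(1+B^*B)^{-1}V^*,\qquad h_\zeta=\tilde V^*(1+BB^*)^{-1}\tilde V,\tag{2.3}$$
$$\Phi(z+\xi,\eta)-\Phi(z,\eta)=\log|\det(1-\xi R)|^2+\log\det(1+B^*B).\tag{2.4}$$
Since $B'=-N^{-1/2}\tilde VV$, Proposition 5 gives
$$\|B'\|\le N^{-1/2}(1+\|B\|^2)\,\|h_\zeta^{1/2}g_\zeta^{1/2}\|=o(1+\|B\|^2).$$
So $\|B\|$ remains $o(1)$ along rays from the origin. By (2.3), $V$ cannot blow up along such a ray. This proves invertibility.

Write $B=\sum_{j\ge1}B_j\zeta^j$, and average (2.4) over $|\zeta|=2r$. The first term on the right is harmonic. The second equals $(1+o(1))\|B\|_{\rm HS}^2$. Green's formula and Proposition 5 yield
$$\sum_j\|B_j\|_{\rm HS}^2(2r)^{2j}=(2r)^2+o(1).$$
As $\|B_1\|_{\rm HS}^2=N^{-1}\operatorname{Tr}gh=1+o(1)$, part (a) follows.

For (b), put $\zeta=\xi_1+i\xi_2$ and $\bar\zeta'=\xi_1-i\xi_2$. Then $V(\zeta')^*Q_xV(\zeta)$ is holomorphic for $|\xi_1|,|\xi_2|\le2r$. Its norm is $O(1)$, because $VV^*\le2g_\zeta$ and $\operatorname{Tr}|Q_x|g_\zeta\lesssim1$. For real $\xi_1,\xi_2$ we have $\zeta=\zeta'$, and Proposition 6 bounds the norm by $2N^{-\tau/1000}$.

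Apply the two-constants theorem in each variable. This gives the bound $N^{-c_0}$ for $|\xi_1|,|\xi_2|\le r$. We conclude by using $g_\zeta\le VV^*$. ∎

## 3 Change of variables for the smallest singular values

In Sections 3 and 4, $\nu$ is small and
$$k=\lfloor N^\nu\rfloor,\qquad\theta=k^6/N,\qquad\eta=k/N,\qquad m=\sqrt{1-|z|^2}.$$
We apply Section 2 with $\nu/4$ in place of $\nu$. W.o.p.,
$$Nms_j=(1+o(1))\frac{\pi j}2\quad(k\le j\le k^2),\qquad\sum_{j>k^2}(Ns_j)^{-2}\lesssim k^{-2}.\tag{3.1}$$
Indeed, $N^{-1}\operatorname{Tr}g(tj/N)\to m$ for each $t>0$, uniformly in these $j$. The first claim follows from the continuity theorem for Stieltjes transforms. The second follows from $\operatorname{Tr}g(k^2/N)\lesssim N$.

The Ginibre matrix satisfies $|N^{-1}\operatorname{Tr}g-m|\prec(N\eta)^{-1}$ at $z=0$ for $N^{-1+\epsilon}\le\eta\le1$, with $m=m(0,\eta)$ [AEK]. Hence its singular values satisfy (3.1) with $m=1$.

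Let $Y_>$ be the part of the singular value decomposition of $Y$ with indices $j>k$. Choose $N\times k$ isometries $\mathsf U,\mathsf V$ onto the kernels of $Y_>^*$ and $Y_>$, as measurable functions of $Y_>$. Then
$$Y=Y_>+\mathsf U\Lambda\mathsf V^*$$
for a $k\times k$ matrix $\Lambda$.

We condition on $(A,Y_>)$. After discarding realizations of negligible total probability, we may assume that the estimates above hold with overwhelming conditional probability.

Let $\mathbb P_0$ be the law under which $\Lambda=U_1\operatorname{diag}(s_1,\dots,s_k)V_1^*$ has independent factors, $U_1,V_1$ are Haar unitary, and the $y_i=s_i^2$ have density proportional to
$$\prod_{i<j\le k}(y_j-y_i)^2\prod_{i\le k}\omega(y_i),\qquad\omega(y)=\mathbf 1_{0<y<s_{k+1}^2}\prod_{j>k}(s_j^2-y)^2.\tag{3.2}$$

**Lemma 8.** *The conditional law of $\Lambda$ has density $1+O(k^{-1/2})$ with respect to $\mathbb P_0$.*

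*Proof.* By the Jacobian of the singular value decomposition, $\mathbb P_0$ is the conditional law under Lebesgue measure. The required density is therefore proportional to
$$\exp\Big[-\frac N\theta\big(\|\Lambda\|_{\rm HS}^2-2\operatorname{Re}\operatorname{Tr}\Lambda^*\mathsf U^*A\mathsf V\big)\Big].$$
We have $\|\Lambda\|_{\rm HS}^2\le ks_{k+1}^2\lesssim k\eta^2$. By Proposition 5,
$$\|\mathsf U^*A\mathsf V\|_{\rm HS}^2\lesssim\eta^2\operatorname{Tr}hAgA^*\lesssim\eta^2k^6.$$
Since $N\eta^2/\theta=k^{-4}$, the exponent is $O(k^{-1/2})$. ∎

Let $Y_>^+$ be the pseudo-inverse of $Y_>$. Define
$$\Sigma(\zeta)=-m\sqrt N\,\zeta\,\mathsf U^*(1-\zeta Y_>^+/\sqrt N)^{-1}\mathsf V,\qquad\Sigma_1=\Sigma'(0).$$
These matrices depend only on $Y_>$.

**Lemma 9.** *Locally uniformly in $\zeta$, the inverse above exists, and*
$$\|\Sigma(\zeta)-\zeta\Sigma_1\|_{\rm HS}=o(k),\qquad\|\Sigma_1\|=o(k),\qquad\|\Sigma_1\|_{\rm HS}=(1+o(1))k.$$

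*Proof.* We have $Y_>^+=R+g^{1/2}\Xi h^{1/2}$. In the singular bases, $\Xi$ is diagonal, with entries $-s_j/\eta$ for $j\le k$ and $\eta/s_j$ for $j>k$. Thus $\|\Xi\|\lesssim1$. With $\xi=\zeta/\sqrt N$, the resolvent identity gives
$$\det(1-\xi Y_>^+)=\det(1-\xi R)\det(1+B\Xi),$$
$$-\xi h^{1/2}(1-\xi Y_>^+)^{-1}g^{1/2}=(1+B\Xi)^{-1}B.$$
Moreover $\|\mathsf U^*h^{-1/2}\|$ and $\|g^{-1/2}\mathsf V\|$ are $O(\eta^{1/2})$. Lemma 7(a) now proves every claim except the last.

For the last claim, put $\eta_0=\sqrt k/N$. Let $g_>,h_>$ be the parts of $g(\eta_0),h(\eta_0)$ with $j>k$. Averaging $\operatorname{Tr}g(\eta_0)h(\eta_0)$ over $U_1,V_1$ gives
$$\operatorname{Tr}(\gamma\mathsf V\mathsf V^*+g_>)(\gamma\mathsf U\mathsf U^*+h_>),\qquad\gamma=\frac1k\sum_{j\le k}\frac{\eta_0}{s_j^2+\eta_0^2}.$$
Here $g_>\lesssim k^{-1/2}g(\eta)$, so $\gamma=(1+o(1))Nm/k$ w.o.p. Hence $\gamma\mathsf V\mathsf V^*\lesssim g(\eta)$. The same bounds hold for $h$. Proposition 5, applied at $\eta$ and at $\eta_0$, now gives
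$$(Nm/k)^2\,\|\mathsf U^*\mathsf V\|_{\rm HS}^2=(1+o(1))N.\qquad∎$$

Set $x_j=(Nms_j)^{-1}$ and $x_j^\Gamma=(Ns_j(\Gamma))^{-1}$.

**Lemma 10.** *Fix $\epsilon\in(0,1)$. Uniformly over coordinatewise increasing functions $\psi\ge0$ of $k$ variables,*
$$\mathbb E_0\psi(x)\le(1+o(1))\,\mathbb E\psi\big((1+\epsilon)x^\Gamma\big).$$
*If $\psi\le1$, then also $\mathbb E_0\psi(x)\ge\mathbb E\psi\big((1-\epsilon)x^\Gamma\big)-o(1)$.*

*Proof.* The density (3.2) is log-supermodular on the ordered cone. Under such a density, increasing functions are positively correlated [KR]. Hence, if $\omega/\omega'$ is nonincreasing, the law with weight $\omega$ is stochastically smaller than the law with weight $\omega'$.

In terms of the exterior points $y_j,y_j'$ with $j>k$, it is enough that $y_{k+1}\le y'_{k+1}$ and
$$\sum_{j>k}\Big(\frac1{y_j-y}-\frac1{y_j'-y}\Big)\ge0\qquad\text{for }0<y<y_{k+1}.$$
Take $y_j=(Nms_j)^2$ and $y_j'=(Ns_j(\Gamma)/(1-\epsilon))^2$, where both sequences obey (3.1). The terms with $j\le k^2$ are nonnegative. Those with $j\le2k$ sum to at least $c\epsilon/k$. The terms with $j>k^2$ sum to $O(k^{-2})$. So the condition holds.

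For $\Gamma$, the conditional law of the first $k$ squared singular values is exactly of the form (3.2). Averaging over its exterior points gives the second inequality. The first is proved in the same way, with the roles exchanged. ∎

## 4 Proof of Theorem 3

By the Schur complement formula, the points $\sqrt N(\lambda_i-z)$ in any fixed disc are the zeros of
$$\mathcal P(\zeta)=\det\big(1+\operatorname{diag}(x)\mathcal W(\zeta)\big),\qquad\mathcal W(\zeta)=U_1^*\Sigma(\zeta)V_1.$$
By Lemma 8 we may work under $\mathbb P_0$.

Let $\Gamma'$ be an independent copy of $\Gamma$. The function $\det(\Gamma+\zeta\Gamma'/\sqrt N)/\det\Gamma$ has the law of
$$\mathcal P^\Gamma(\zeta)=\det\big(1+\zeta\operatorname{diag}(x^\Gamma)\mathcal Z\big),$$
where $\mathcal Z$ is an independent $N\times N$ matrix of standard complex Gaussians. By [K], the zeros of $\det(\Gamma+\lambda\Gamma')$ form a determinantal process with kernel
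$$\frac N\pi\,\frac{(1+\lambda\bar\mu)^{N-1}}{[(1+|\lambda|^2)(1+|\mu|^2)]^{(N+1)/2}}.$$
So the zeros of $\mathcal P^\Gamma$ converge to the Ginibre process. It remains to compare $\mathcal P$ with $\mathcal P^\Gamma$.

*Summability.* Let $\varphi(x)=\min(x,1)^{3/2}+\log_+x$ and $Z=\sum_j\varphi(x_j)$. For $\Gamma$ at $z=0$, write $\bar g=N^{-1}\operatorname{Tr}g(\eta)$ with any $\eta>0$. Gaussian integration by parts gives $\eta\,\mathbb E\bar g+\mathbb E\bar g^2=1$. Hence $\mathbb E\#\{j:Ns_j(\Gamma)\le t\}\le2t$ for all $t>0$.

The squared singular values of $\Gamma$ are determinantal with a positive semidefinite kernel. Their correlation functions are therefore bounded by products of the one-point function. It follows that $\sum_j\varphi(2x_j^\Gamma)$ has bounded moments of all orders. By Lemma 10, so does $Z$.

*Truncation.* Expand
$$\mathcal P=\sum_I\Big(\prod_{i\in I}x_i\Big)\det\mathcal W_I$$
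in principal minors. Distinct minors are orthogonal, by invariance under diagonal phases. Let $\mathfrak e_r$ be the $r$-th elementary symmetric polynomial. For $|I|=r$, Schur orthogonality and Maclaurin's inequality give
$$\mathbb E_0|\det\mathcal W_I|^2=\binom kr^{-2}\mathfrak e_r(\Sigma^*\Sigma)\le\binom kr^{-1}\Big(\frac{\|\Sigma\|_{\rm HS}^2}k\Big)^r\le(Cr)^r.$$
For $t\ge1$ we have
$$\mathfrak e_r(x_1^2,x_2^2,\dots)\le t^{-r}\prod_j(1+tx_j^2)\le t^{-r}e^{Ct^{3/4}Z}.$$
Take $t$ to be a large multiple of $r+1$. Let $\mathcal P_J$ be the sum over $I\subset\{1,\dots,J\}$. Locally uniformly in $\zeta$,
$$\mathbb E_0\big[|\mathcal P|^2\,\big|\,x\big]\le e^{C(1+Z)^4},\qquad\mathbb E_0\big[|\mathcal P-\mathcal P_J|^2\,\big|\,x\big]\le e^{C(1+Z)^4}\sum_{j>J}x_j^2.\tag{4.1}$$
If $Z<J$, the last sum is at most $Z(Z/J)^{1/3}$. By analyticity, $\mathcal P-\mathcal P_J\to0$ locally uniformly in probability as $J\to\infty$, uniformly in $N$. The same holds for $\mathcal P^\Gamma$.

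*Fixed $J$.* By Lemma 9, the first $J$ columns of $\Sigma_1V_1$ have Gram matrix $k(1+o(1))$ in probability. Indeed, each entry of this Gram matrix has variance $O(k^{-2}\operatorname{Tr}(\Sigma_1^*\Sigma_1)^2)=o(k^2)$. Since $U_1$ is Haar, the $J\times J$ corner of $\mathcal W(\zeta)$ converges in law to that of $\zeta\mathcal Z$. It is independent of $x$.

By Lemma 10, $(x_1,\dots,x_J)$ and $(x_1^\Gamma,\dots,x_J^\Gamma)$ have the same subsequential limits. So the same is true of $\mathcal P$ and $\mathcal P^\Gamma$. Both functions equal $1$ at the origin. By Hurwitz's theorem, the zeros of $\mathcal P$ converge in law to the Ginibre process.

Finally, Jensen's formula and (4.1) bound all moments of the number of zeros in a fixed disc. The discarded realizations have negligible probability and carry at most $N$ points. Hence the correlation functions converge as well. ∎

## 5 Proof of Theorem 2

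If $(X-\lambda)\psi=0$, then $\psi\psi^*\le\eta g$ at $z=\lambda$. The same holds for left eigenvectors with $h$ in place of $g$. So (i) follows from Proposition 4.

The next lemma gives (ii). In this section $0\le\theta\le N^{-1+\tau/2}$.

**Lemma 11.** *For every $\epsilon>0$ there is an event $\mathcal G$, holding w.o.p., such that $\mathbb P(\mathcal G,\ Ns_1\le r)\lesssim N^\epsilon r^2$ for all $r>0$ and $|z|\le1-\kappa$.*

*Proof.* We may assume $r\le1$ and $\epsilon<\tau/1000$. Let $\eta=N^{-1+\epsilon}$, and let $\mathcal G$ be the event on which Propositions 4 and 6 hold at $\eta$ for all $z$.

Let $\psi_x$ be a unit vector annihilated by all rows of $Y$ except row $x$. Write $Y\psi_x=\beta_xe_x$, so that $|\beta_x|=\|Y^{-1}e_x\|^{-1}$. Put $\|\psi\|_x^2=\sum_yS_{xy}|\psi(y)|^2$.

Suppose that $\mathcal G$ holds and $Ns_1\le r$. The left singular vector $u_1$ satisfies $|u_1(x)|^2\le2\eta h_{xx}\lesssim\eta$. So $|u_1(x)|^2\ge1/(2N)$ for at least $c/\eta$ sites. At each of them, $|\beta_x|\le s_1/|u_1(x)|\le2r/\sqrt N$.

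At such a site we use the identity
$$\psi_x=\beta_xRe_x+\eta g\psi_x.$$
By Proposition 4, the first term has norm $o(1)$ and $\|\cdot\|_x$-norm $o(N^{-1/2})$. By Proposition 6,
$$\|\eta g\psi_x\|_x^2=N^{-1}\|\eta g\psi_x\|^2+O(\eta N^{-\tau/1000}).$$
Hence $\|\psi_x\|_x^2\ge1/(2N)$.

Given the other rows, $\beta_x$ is complex Gaussian with variance at least $\|\psi_x\|_x^2/2$. So the event $\{|\beta_x|\le2r/\sqrt N,\ \|\psi_x\|_x^2\ge1/(2N)\}$ has probability $O(r^2)$. By Markov's inequality, it occurs at $c/\eta$ sites with probability $O(N\eta r^2)$. ∎

**Lemma 12.** *Let $\eta_-=N^{-1-\nu}$, $0<b\le1/2$ and $f\in C_c^\infty(\mathbb C)$. For each fixed $q\ge1$,*
$$\mathbb E\Big|\sum_if\big(N^b(\lambda_i-z)\big)-\frac1{4\pi}\int\Delta f(\zeta)\,\Phi(z+N^{-b}\zeta,\eta_-)\,d^2\zeta\Big|^q\lesssim N^{-\nu}.$$

*Proof.* By Girko's formula, the difference vanishes if $\eta_-$ is replaced by $0$. Split the singular values at $1/N$ and use (2.2). This gives
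$$0\le\Phi(\cdot,\eta_-)-\Phi(\cdot,0)=\sum_j\log(1+\eta_-^2/s_j^2)\prec\log(1+\eta_-^2/s_1^2)+N^{-2\nu}.$$
Lemma 11 bounds the $q$-th moment of the right side on $\mathcal G$ by $N^{\epsilon-2\nu}\log N$. The exceptional event does not matter, since both quantities in the statement have polynomially bounded moments. ∎

For $\eta=N^{-1+\epsilon}$, the monotonicity of $\eta\operatorname{Tr}g$ gives, w.o.p.,
$$0\le\Phi(z,\eta)-\Phi(z,\eta_-)=2\int_{\eta_-}^\eta\operatorname{Tr}g\lesssim N^\epsilon\log N.\tag{5.1}$$
Also $\Delta_z\Phi(z,\eta)=4N(1+O(N^{-c}))$ by Proposition 5. Combining these two facts with Lemma 12 and integrating by parts proves (iii). ∎

## 6 Proof of Theorem 1

Take $\nu$ small. Let $\theta_*=\lfloor N^\nu\rfloor^6/N$ and $\eta_-=N^{-1-\nu}$. For real $f\in C_c^\infty(\mathbb C)$ put
$$\mathcal X_f=\frac1{4\pi}\int\Delta f(\zeta)\,\Phi(z+\zeta/\sqrt N,\eta_-)\,d^2\zeta.$$
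By (5.1) and Proposition 5, $\mathcal X_f\prec1$.

Joint moments of linear statistics determine the correlation functions, by inclusion-exclusion and approximation by product functions. In view of Theorem 3 and Lemma 12, it suffices to show that $\mathbb E\prod_{i\le n}\mathcal X_{f_i}$ changes by $o(1)$ as $\theta$ runs over $[0,\theta_*]$.

Let $\partial_{xy}$ be the holomorphic derivative in the entry $(x,y)$. Then
$$\frac d{d\theta}\mathbb EF=\sum_{x,y}(N^{-1}-S_{xy})\,\mathbb E\,\partial_{xy}\bar\partial_{xy}F,\qquad\partial_{xy}\Phi=R_{yx},\qquad\partial_{xy}\bar\partial_{xy}\Phi=h_{xx}g_{yy}.$$
It is therefore enough to prove the following bounds at $\eta_-$, for bounded $\zeta,\zeta'$:
$$\sum_x(h_\zeta)_{xx}\operatorname{Tr}Q_xg_\zeta\prec N^{1-7\nu},\qquad\sum_x\langle R_{\zeta'}e_x,Q_xR_\zeta e_x\rangle\prec N^{1-7\nu}.\tag{6.1}$$

Let $\hat\eta=N^{-1+400\nu}$, and let hats denote evaluation at $\hat\eta$. With $\varrho=(\hat\eta^2-\eta_-^2)/\hat\eta\le\hat\eta$, we have
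$$g=\frac{\eta_-}{\hat\eta}\hat g+\varrho\,\hat g^{1/2}g\hat g^{1/2},\qquad R=\hat R+\hat g^{1/2}\Psi,\qquad\Psi=\varrho\,\hat g^{1/2}R.$$

By (2.2), $\operatorname{Tr}g=\operatorname{Tr}h\prec N^{1+\nu}$. Lemma 7(b) then gives
$$\operatorname{Tr}Q_xg\prec N^{-401\nu}+N^{401\nu-c_0}.$$
This proves the first bound in (6.1) if $\nu\le c_0/500$.

For the second bound, note that $\|\hat g^{1/2}\Psi\|_{\rm HS}^2\le\|R\|_{\rm HS}^2\prec N^{2+2\nu}$ and $\|\Psi\|_{\rm HS}^2\prec N^{1+402\nu}$. By Lemma 7(b), the term containing two factors $\Psi$ is $\prec N^{1+402\nu-c_0}$. Taking $\zeta=\zeta'$ in this estimate also shows that
$$\sum_{x,y}(S_{xy}+N^{-1})\,|(\hat g^{1/2}\Psi)_{yx}|^2\prec N^{1+2\nu}.$$
By Proposition 4, the same sum for $\hat R$ is $O(N^{1-40\nu})$. By Cauchy-Schwarz, the remaining terms are $\prec N^{1-19\nu}$. This proves (6.1). ∎

## Appendix A. The local law

### A.1 The flow

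Fix $z$, and fix $\theta$ and $\eta\in(0,1]$ satisfying (2.1). Let $m,u,M$ be the corresponding constants.

Let $X_t$ have independent complex Brownian entries, started at $0$. Their variance rate is $S_{xy}$ for $t\le1-\theta$ (the *band phase*) and $1/N$ afterwards. Then $X_1$ has the law of $X^\theta$. We evaluate the resolvent of $X_t-z$ at
$$\eta_t=\eta+(1-t)m,$$
so that $G_0=M$. We consider times $t\le1$ with $\eta_t\ge N^{-1+\nu}$, and we set
$$\delta=N^{-\nu/20},\qquad\ell_t=\min(L,W/\sqrt{\eta_t}).$$
From now on $\eta$ stands for $\eta_t$ when the time is clear.

Greek indices run over $\mathbb Z_L^d\times\{+,-\}$. We write $\sigma$ for both the vector of signs and the associated diagonal matrix. For real vectors $f,q$ we write $F,Q$ for the associated diagonal matrices. Let
$$\mathsf S=\begin{pmatrix}0&S\\S&0\end{pmatrix},\qquad\mathsf L=1-\mathsf S.$$
Let $\mathsf S_t$ be the matrix of variance rates of $H_t$. It equals $\mathsf S$ in the band phase. Define
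$$T_{\alpha\beta}=|G_{\alpha\beta}|^2,\qquad a_\alpha=\operatorname{Im}G_{\alpha\alpha}-m,\qquad w=\sigma a,\qquad D=\operatorname{diag}(\mathsf S_ta).$$
We have $G^*=-\sigma G\sigma$, so $T$ is symmetric. Ward's identity reads $T\mathbf 1=(m+a)/\eta$. Since $\operatorname{Tr}g=\operatorname{Tr}h$, we have $w\perp\mathbf 1$.

Itô's formula gives, for deterministic $q$,
$$dG=-G\,dH\,G+iGDG\,dt,\tag{A.1}$$
$$dw=T\mathsf S_tw\,dt+d\mathcal N,\qquad\langle f,d\mathcal N\rangle=i\operatorname{Tr}(dH\,G\sigma FG),\tag{A.2}$$
$$d(Tq)=(T\mathsf S_tTq+b[q])\,dt+d\mathcal N[q].\tag{A.3}$$
Here $b[q]_\alpha=2\operatorname{Re}(iGDGQG^*)_{\alpha\alpha}$ and $d\mathcal N[q]_\alpha=-2\operatorname{Re}(G\,dH\,GQG^*)_{\alpha\alpha}$.

By the *rate* of a martingale we mean the time derivative of its quadratic variation. The rate of $\int\operatorname{Tr}(C\,dH)$ is
$$\mathcal Q(C)=\sum_{\alpha,\beta}(\mathsf S_t)_{\alpha\beta}|C_{\alpha\beta}|^2.$$

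We bound scalar and vector martingales by the Burkholder-Davis-Gundy inequality. For a continuous symmetric $n\times n$ matrix martingale $\mathcal M$ started at $0$, we use the following bound [BGM]:
$$\Big\|\int(d\mathcal M)^2\Big\|\le v\quad\Longrightarrow\quad\mathbb P(\|\mathcal M\|\ge x)\le2ne^{-x^2/2v}.\tag{A.4}$$

### A.2 Deterministic estimates

Let $\mathsf S_{s,t}=\int_s^t\mathsf S_r\,dr$. Define the commuting symmetric matrices
$$\Theta_t=(1-T_0\mathsf S_{0,t})^{-1}T_0,\qquad P_{s,t}=\Theta_s\mathsf S_{s,t},\qquad U_{s,t}=(1-P_{s,t})^{-1}=1+\Theta_t\mathsf S_{s,t}.$$
They satisfy $\dot\Theta=\Theta\mathsf S_t\Theta$, $\partial_tU=\Theta_t\mathsf S_tU$ and $\partial_sU=-\Theta_s\mathsf S_sU$. Their entries are nonnegative, and
$$\Theta_t\mathbf 1=\frac m{\eta_t}\mathbf 1,\qquad U_{s,t}\mathbf 1=\frac{\eta_s}{\eta_t}\mathbf 1,\qquad P_{s,t}\mathbf 1=\Big(1-\frac{\eta_t}{\eta_s}\Big)\mathbf 1.$$

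For a symmetric matrix $C$, let $\mathcal L[C]=\operatorname{diag}(C\mathbf 1)-C$ be the Laplacian with conductances $C$. Our reference form is
$$\Omega_t=\frac{\mathsf L}{\eta_t(\eta_t+\mathsf L)}\le\frac1{\eta_t}.$$
Inverses of $\mathsf L$ and $\Omega_t$ are taken on $\mathbf 1^\perp$.

**Lemma 13.** *For $s\le t$ the following hold.*

*(a) $U_{s,t}\asymp(\eta_s+\mathsf L)/(\eta_t+\mathsf L)$, $\ |\Theta_t|\lesssim(\eta_t+\mathsf L)^{-1}$ and $|\mathsf S_{s,t}|\lesssim\eta_s|\mathsf S|$.*

*(b) $\mathcal L[\Theta_t]\lesssim\Omega_t$, $\ 1-\mathsf S_t\lesssim\eta_t\Omega_t$ and $U_{s,t}\Omega_sU_{s,t}\lesssim\Omega_t$.*

*(c) The entries of $\mathsf S^2\mathsf L^{-1}$ and $\Theta_t\mathsf S_s$ are $O(\delta^{10})$. Those of $U_{s,t}-1$ are $O(\eta_s\delta^{10})$.*

*(d) The entries of $\Theta_t,P_{s,t},U_{s,t}$ at distance greater than $\ell_t\log^2N$ are negligible.*

*Proof.* Our assumptions on the profile give $1-\hat s(\mathbf k)\asymp\min(1,W^2|\mathbf k|^2)$ and $1+\hat s\gtrsim1$.

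On vectors $(f,f)$, the matrix $T_0$ acts as $u$ and $\mathsf S$ acts as $S$. In the band phase,
$$1-tu\hat s=\eta_t/\eta_0+tu(1-\hat s)\asymp\eta_t+1-\hat s.$$
On vectors $(f,-f)$, the matrix $T_0$ acts as $u_-=2m^2-u\in[-1+c,1]$ and $\mathsf S$ acts as $-S$. There $1+tu_-\hat s\asymp1$.

In the second phase, $\theta$ and $\eta_t$ are much smaller than the spectral gap of $\mathsf L$, which is $\gtrsim W^2/L^2\ge N^{\tau-1}$. So the same estimates hold there. This proves (a) and (b).

Since $d\ge2$,
$$\frac1N\sum_{\mathbf k\ne0}\frac{\hat s(\mathbf k)^2}{1-\hat s(\mathbf k)}\lesssim\frac{\log N}{W^d}.$$
Together with $\Theta_t=T_0+T_0\mathsf S_{0,t}\Theta_t$ and $(N\eta_t)^{-1}\le\delta^{20}$, this proves (c).

Part (d) is vacuous in the second phase, where $\ell_t=L$. In the band phase, the $n$-th term in the Neumann series of $\Theta_t$ has mass at most $e^{-cn\eta_t}$. Its profile is that of a symmetric $n$-step walk of range $C_0W$. Hoeffding's inequality gives (d). ∎

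### A.3 The induction

Put $E=T-\Theta$ and $\mathcal E=\mathcal L[E]$. By Ward's identity, $E=\operatorname{diag}(a)/\eta-\mathcal E$.

Fix $p\ge2$ with $(2N)^{1/p}\le\delta^{-1/50}$ for large $N$. Let $|y|_p$ be the $\ell^p$ norm with respect to the uniform probability measure. Then $|y|_p\le\|y\|_\infty\le\delta^{-1/50}|y|_p$.

Proposition 4 is contained in the following result.

**Proposition 14.** *W.o.p., at all times under consideration,*
$$\max_{\alpha,\beta}|(G-M)_{\alpha\beta}|\le\delta,\qquad\pm\mathcal E\le\delta^{1/2}\Omega.\tag{A.5}$$
*Moreover, uniformly in deterministic $q$ with $\|q\|_\infty\le1$,*
$$|E_tq|_p\prec\delta^{1/4}/\eta_t.\tag{A.6}$$
*Finally, for every $\epsilon>0$, w.o.p.*
$$G_{\alpha\beta}\text{ is negligible whenever }|\alpha-\beta|>N^\epsilon\ell_t.\tag{A.7}$$

Let $K=N^{\epsilon_0}$, where $\epsilon_0$ is much smaller than $\nu/p$. Choose times $0=t_0<t_1<\cdots$ with $\eta_{t_j}/\eta_{t_{j+1}}\le K$. Boundedly many are needed. The proposition is trivial at $t_0$. We assume it on $[0,t_j]$ and prove it on $[0,t_{j+1}]$.

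Stop all processes at the first time that (A.5) fails. Before that time $\|D\|\le\delta$, $\|Ge_\alpha\|^2\lesssim1/\eta$, and the entries of $\mathsf S_tT$ are $O(\delta^2)$. Also,
$$\|[G,F]\|_{\rm HS}^2=2\langle f,\mathcal L[T]f\rangle\lesssim\langle f,\Omega f\rangle,\qquad\|E\|\lesssim\frac{\delta^{1/2}}\eta,\qquad\|E\|_{p\to p}\lesssim\frac{\delta^{1/p}}\eta.\tag{A.8}$$
The last bound follows by interpolation with $\|E\|_{\infty\to\infty}\lesssim1/\eta$.

If $q$ is a column of $\mathsf S_t$, the entrywise bound in (A.5) gives $\|Q^{1/2}(\operatorname{Im}G)Q^{1/2}\|\lesssim\delta$. Applying this column by column, we get
$$\mathcal Q\big((\operatorname{Im}G)^{1/2}C\big)\lesssim\delta\|C\|_{\rm HS}^2,\qquad\mathcal Q(GC)\lesssim\frac\delta\eta\|C\|_{\rm HS}^2.\tag{A.9}$$
The same holds with $G^*$ in place of $G$, or with the resolvent factor on the right. Finally, in (A.3),
$$|b[q]_\alpha|\lesssim\delta\eta^{-1/2}\|GQG^*e_\alpha\|,\qquad\text{rate}(\mathcal N[q]_\alpha)\lesssim\delta^2\|GQG^*e_\alpha\|^2.\tag{A.10}$$

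**Step 1: the Dirichlet form.** Write $\mathcal L=\mathcal L[T]$, $\mu=T\mathbf 1$ and $v_\alpha=\sum_\beta T_{\alpha\beta}(f_\alpha-f_\beta)^2$. Splitting an increment of $f$ into three consecutive increments gives
$$\langle f,\mathcal L[T\mathsf S_tT]f\rangle=\sum_{\alpha,\beta}(\mathsf S_t)_{\alpha\beta}\Big[v_\alpha\mu_\beta+\tfrac12\mu_\alpha\mu_\beta(f_\alpha-f_\beta)^2-2\mu_\beta(\mathcal Lf)_\alpha(f_\alpha-f_\beta)-(\mathcal Lf)_\alpha(\mathcal Lf)_\beta\Big].$$
Replacing $\mu$ by the constant $m/\eta$ changes this by $O(\delta/\eta)\langle f,\Omega f\rangle$. Here we use $\mathcal L\lesssim\Omega$, $\mathcal L^2\lesssim\Omega/\eta$ and Lemma 13(b). After the replacement, the expression is the form of
$$(m/\eta)^2-(\Theta-\mathcal E)\mathsf S_t(\Theta-\mathcal E).$$
On the other hand, $\frac d{dt}\mathcal L[\Theta]=(m/\eta)^2-\Theta\mathsf S_t\Theta$. We also have $\pm\mathcal E\mathsf S_t\mathcal E\le\delta\Omega/\eta$.

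The term $GDG$ in (A.1) gives an error of the same order, because $[GDG,F]=[G,F]DG+GD[G,F]$. Thus
$$d\mathcal E=(\Theta\mathsf S_t\mathcal E+\mathcal E\mathsf S_t\Theta+\mathcal R)\,dt+d\mathcal M,\qquad\pm\mathcal R\lesssim\frac\delta\eta\,\Omega,$$
where $\langle f',d\mathcal Mf\rangle=-\operatorname{Re}\operatorname{Tr}(dH\,G[F',[F,G^*]]G)$. Duhamel's formula gives
$$\mathcal E_t=\int_0^tU_{s,t}(\mathcal R\,ds+d\mathcal M)U_{s,t}.$$
By Lemma 13(b), the part involving $\mathcal R$ is $O(\delta\log N)\Omega_t$.

For the other part, conjugate by $\Omega_t^{-1/2}$ and test the matrix rate at time $s$ on a unit vector $f_0\perp\mathbf 1$. Put $f=U\Omega_t^{-1/2}f_0$ and $C=[F,G^*]$. Then $\|C\|_{\rm HS}\lesssim1$ by (A.8). The tested rate is at most $\sum_l\mathcal Q(G[F_l,C]G)$, where
$$\sum_lf_lf_l^{\mathsf T}=U^2\Omega_t^{-1}\lesssim\Omega_s^{-1}\lesssim\eta_s+\eta_s^2\,\mathsf S^2\mathsf L^{-1}.$$
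The sum over $l$ is linear and monotone in this matrix, so we may treat the two terms separately.

For the first term take $f_l=\eta_s^{1/2}e_l$. The contribution is
$$O\big(\eta_s\delta^2(\|CG\|_{\rm HS}^2+\|GC\|_{\rm HS}^2)\big)=O(\delta^2/\eta_s).$$
For the second term, Lemma 13(c) gives $\sum_l\|[F_l,C]\|_{\rm HS}^2\lesssim\eta_s^2\delta^{10}$. By (A.9), its contribution is $O(\delta^{11}/\eta_s)$. Now (A.4) yields
$$\|\Omega_t^{-1/2}\mathcal E_t\Omega_t^{-1/2}\|\prec\delta.\tag{A.11}$$

**Step 2: local averages of $T$.** We claim that
$$\max_{\alpha,\beta}(\mathsf S_tT)_{\alpha\beta}\prec\delta^{2.48}.\tag{A.12}$$
In the second phase this follows from Ward's identity. In the band phase, let $q$ be a column of $\mathsf S$ and let $y=Tq$. By (A.3),
$$y_t=\Theta_tq+\int_0^tU_{s,t}\big((E\mathsf Sy+b[q])\,ds+d\mathcal N[q]\big).$$
Split $U=(U-1)+1$.

Both $E\mathsf Sy$ and $b[q]$ have $\ell^1$ norm $O(\eta_s^{-2})$. If $f$ is a row of $U-1$, then by (A.9) the rate of $\langle f,d\mathcal N[q]\rangle$ is at most $C\delta\eta_s^{-1}\|f\|_\infty^2(\operatorname{Tr}GQG^*)^2$. By Lemma 13(c), the term $\Theta_tq$ and all terms containing $U-1$ are $\prec\delta^{10}$ entrywise.

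For the identity part, note that
$$\|GQG^*e_\alpha\|\le\|GQ^{1/2}\|\,\|Q^{1/2}G^*e_\alpha\|\lesssim\delta^{3/2}\eta^{-1/2}.$$
So (A.8) and (A.10) give
$$|y_t|_p\le O_\prec(\delta^{5/2})+C\delta^{1/p}\int_0^t|y_s|_p\,\frac{ds}{\eta_s}.$$
Gronwall's inequality proves (A.12).

The martingale part of $G_{\alpha\beta}$ has rate $(T\mathsf S_tT)_{\alpha\beta}\prec\delta^{2.48}/\eta$. It is therefore $\prec\delta^{1.24}$. By (A.1),
$$\max_{\alpha,\beta}|(G_t-M)_{\alpha\beta}|\prec\delta^{1.24}+\sup_{s\le t}\|w_s\|_\infty.\tag{A.13}$$

**Step 3: the soft mode.** By (A.2),
$$w_t=\int_0^tU_{s,t}\,(E\mathsf S_sw\,ds+d\mathcal N).$$
The matrix $U$ amplifies by as much as $\eta_s/\eta_t$, so both terms require a cancellation.

Consider first the martingale. Its identity part is $\prec\delta^{1.24}$, by Step 2. Let $f$ be a row of $U-1$. By Lemma 13, $\langle f,\Omega_sf\rangle\lesssim\delta^{10}$. We have $G\sigma FG=-\sigma G^*FG$. The matrix $G^*GF$ is block diagonal, so it does not contribute to $\mathcal Q$. Hence the rate of $\langle f,d\mathcal N\rangle$ is
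$$\mathcal Q(G^*[F,G])\lesssim\delta^{11}/\eta_s.$$

Now consider the drift. On the support of $\mathsf S_s$ we have $a_\alpha w_\beta=-a_\beta w_\alpha$. This gives the divergence form
$$\langle f,E\mathsf S_sw\rangle=-\sum_\alpha(\mathcal Ef)_\alpha(\mathsf S_sw)_\alpha+\frac1{2\eta}\sum_{\alpha,\beta}(\mathsf S_s)_{\alpha\beta}(f_\alpha-f_\beta)a_\alpha w_\beta.\tag{A.14}$$

**Lemma 15.** *Let $s\le t_j$ and $t\ge s$, and let $f$ be a row of $P_{s,t}^{\,d}U_{s,t}$. Then $\langle f,E_s\mathsf S_sw_s\rangle\prec\delta^{3/2}/\eta_s$.*

*Proof.* We use the induction hypothesis at the fixed time $s$, without stopping. Fix $\epsilon>0$. Partition the torus into boxes $\mathfrak b$ of side comparable to $\ell_*=\min(L,N^\epsilon\ell_s)$, each carrying both signs. Let $\mathfrak b^*$ be the enlargement of $\mathfrak b$ by a large constant factor. Let $\bar f_{\mathfrak b}$ be the mean of $f$ on $\mathfrak b^*$.

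Let $J_{\mathfrak b}$ be the sum of the terms in (A.14) with $\alpha\in\mathfrak b$. It is unchanged when a constant is subtracted from $f$. By (A.5), (A.7) and Lemma 13(d), w.o.p. and up to a negligible error,
$$|J_{\mathfrak b}|\lesssim\delta^{3/2}\eta^{-1}\ell_*^{d/2}\,\|f-\bar f_{\mathfrak b}\|_{\ell^2(\mathfrak b^*)}.\tag{A.15}$$
Bound the variance on each box by the mean square of increments of length $O(\ell_*)$, and apply Plancherel's theorem. This gives
$$\sum_{\mathfrak b}\|f-\bar f_{\mathfrak b}\|_{\ell^2(\mathfrak b^*)}^2\lesssim\langle f,\min(1,\ell_*^2W^{-2}\mathsf L)f\rangle\lesssim N^{2\epsilon}\eta\,\langle f,\Omega_sf\rangle.$$
By Lemma 13(a),
$$\langle f,\Omega_sf\rangle\lesssim\frac1N\operatorname{Tr}\Big[\frac{\mathsf S^2}{\mathsf L}\Big(\frac\eta{\eta+\mathsf L}\Big)^{2d-1}\Big]\lesssim\frac{\eta^{d/2-1}\log N}{W^d}\le\frac{\log N}{\eta\,\ell_s^d}.$$
Here we have used $d\ge2$ again. So the squares of the bounds (A.15) sum to $O(\delta^3\eta^{-2}N^{(d+3)\epsilon})$.

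Next, resample all entries that have an index outside $\mathfrak b^*$, and call the new resolvent $G'$. We have $G-G'=G(H'-H)G'$. By (A.7), the resampling changes $J_{\mathfrak b}$ by a negligible amount w.o.p.

Thus, w.o.p. and up to a negligible error, $J_{\mathfrak b}$ equals its conditional expectation given the entries inside $\mathfrak b^*$. We may first truncate $J_{\mathfrak b}$ so that (A.15) always holds. The resulting variables split into boundedly many families of independent variables. By Hoeffding's inequality, since $\epsilon$ is arbitrary, $\sum_{\mathfrak b}J_{\mathfrak b}$ is within $O_\prec(\delta^{3/2}/\eta)$ of its mean.

It remains to bound the mean. The vector $\mathbb E[E\mathsf S_sw]$ is translation invariant. By (A.14) it is orthogonal to $\mathbf 1$. So it equals $c\sigma$, and $|c|\lesssim\delta^{3/2}/\eta$ by (A.8). Finally $\langle f,\sigma\rangle=O(1)$ by Lemma 13(a). ∎

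For $s\le t_j$ write $U=\sum_{n<d}P^n+P^dU$, and use $\|P\|_{p\to p}\le1$ and Lemma 15. For $s\ge t_j$ use $\|U\|_{p\to p}\le K$. With (A.8), we obtain
$$|w_t|_p\le O_\prec(\delta^{1.24})+CK\delta^{1/p}\int_0^t|w_s|_p\,\frac{ds}{\eta_s}.$$
Hence $\|w\|_\infty\prec\delta^{1.22}$.

Now (A.11) and (A.13) strictly improve both bounds in (A.5). So, w.o.p., the processes are not stopped before $t_{j+1}$.

**Step 4: proof of (A.6).** Fix $t\in[t_j,t_{j+1}]$. For $s\in[t_j,t]$ put $q_s=U_{s,t}q$ and $y_s=E_sq_s$. Then $\|q_s\|_\infty\le\eta_s/\eta_t\le K$, and
$$dy=\big((\Theta+E)\mathsf S_sy+b[q_s]\big)\,ds+d\mathcal N[q_s].$$
By induction, $|y_{t_j}|_p\prec\delta^{1/4}/\eta_t$. By (A.10), the integrals of the last two terms are $\prec K^C\delta/\eta_t$. Since $\|T\mathsf S_s\|_{p\to p}\le2/\eta_s$, Gronwall's inequality gives $|y_s|_p\prec K^C\delta^{1/4}/\eta_t$.

Insert this bound in Duhamel's formula and use (A.8). We get
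$$|y_t-U_{t_j,t}\,y_{t_j}|_p\prec K^C(\delta^{1/4+1/p}+\delta)/\eta_t.$$
Split $U_{t_j,t}=\sum_{n<d}P^n+P^dU$. The first part contributes at most $d\,|y_{t_j}|_p$.

A row $f$ of $P^dU$ has $\|f\|_2^2\lesssim K^2\ell_{t_j}^{-d}$. By Lemma 13(d) and (A.7) at time $t_j$, we may restrict $q_{t_j}$ in $\langle f,E_{t_j}q_{t_j}\rangle$ to a ball of radius $CN^\epsilon K^{1/2}\ell_{t_j}$. The bound on $\|E\|$ then gives $\langle f,y_{t_j}\rangle\prec K^C\delta^{1/2}/\eta_t$. This proves (A.6) if $\epsilon_0$ is small enough.

**Step 5: proof of (A.7).** Only the band phase matters. Let $r=\ell_t\log^2N$. Apply (A.6) to indicators of complements of balls, and use Lemma 13(d). W.o.p.,
$$\max_\alpha\sum_{\beta:\,|\alpha-\beta|>r}T_{\alpha\beta}\le\delta^{1/5}/\eta.\tag{A.16}$$
We stop the process also when (A.16) fails.

For a fixed integer $n$, let $\mathfrak m=\sum_{\alpha,\beta}|\alpha-\beta|^nT_{\alpha\beta}$. For $x,y\ge0$ we have
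$$(x+y+r)^n\le e(x^n+y^n)+C_nr^n+3^n(x^n\mathbf 1_{y>r}+y^n\mathbf 1_{x>r}).$$
So the term $T\mathsf ST$ contributes at most
$$(4e+o(1))\,\mathfrak m/\eta+C_nNr^n/\eta^2$$
to the drift of $\mathfrak m$. The first coefficient does not depend on $n$.

To treat $GDG$, write $C^{\le x}$ and $C^{>x}$ for the restrictions of a matrix $C$ to distances $\le x$ and $>x$. The matrix $G^{\le x}$ is an average of unitary conjugates of $G$ against a Dirichlet kernel. So $\|G^{\le x}\|\lesssim(\log N)^d/\eta$. Since $G^{\le x}DG^{\le x}$ has range $2x$,
$$\|(GDG)^{>2x}\|_{\rm HS}\lesssim\delta(\log N)^d\eta^{-1}\|G^{>x}\|_{\rm HS}.$$
Square this and integrate against $x^{n-1}dx$. By Cauchy-Schwarz, $GDG$ contributes $o(\mathfrak m/\eta)$ to the drift.

Gronwall's inequality now gives $\mathbb E\mathfrak m\le C_nN^Cr^n$, with $C$ independent of $n$. Markov's inequality with large $n$ proves (A.7). This completes the induction. ∎

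## Appendix B. Estimates for products of resolvents

We keep the notation of Appendix A and stop the flow if (A.5) fails. By (A.1),
$$dg=-(R\,dX\,g+g\,dX^*R^*)+\mathcal R_g\,dt,\qquad dh=-(h\,dX\,R+R^*dX^*h)+\mathcal R_h\,dt,\tag{B.1}$$
where $\pm\mathcal R_g\le\delta g/\eta$ and $\pm\mathcal R_h\le\delta h/\eta$.

### B.1 Proof of Proposition 5

Let $J$ be an $N\times N$ matrix known at a time $t_0$. Let $\partial$ be the holomorphic derivative at $\xi=0$ under $Y\mapsto Y+\xi J$, with $m,\eta_t,\Theta$ held fixed. Then $\partial g=-RJg$ and $\partial h=-hJR$. Put
$$\rho=\operatorname{Tr}hJgJ^*,\qquad v=\partial w.$$
Ward's identity and Cauchy-Schwarz give
$$\|\partial G\|_{\rm HS}^2=\|\bar\partial G\|_{\rm HS}^2=\rho/\eta^2,\qquad\|v\|_2^2\lesssim\rho/\eta.\tag{B.2}$$
By (B.1) and (A.9),
$$d\rho=\big(-\langle v,\mathsf S_tv\rangle+O(\delta\rho/\eta)\big)\,dt+d\mathcal M,\qquad\text{rate}(\mathcal M)\lesssim\delta\rho^2/\eta.\tag{B.3}$$

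**Lemma 16.** *Let $\rho_*$ be deterministic. As long as $\rho\le\rho_*$,*
$$\|v_t-U_{t_0,t}v_{t_0}\|_2\prec(\delta\rho_*/\eta_t)^{1/2}.$$

*Proof.* Differentiating (A.2) shows that the difference equals
$$\int_{t_0}^tU_{s,t}\big(\partial(E\mathsf S_sw)\,ds+d\,\partial\mathcal N\big).$$
Test the drift on a real unit vector $f_0$, and put $f=U_{s,t}f_0$. Then $\langle f,\Omega_sf\rangle\lesssim1/\eta_t$. Differentiating (A.14) produces three terms, which are bounded by constant multiples of
$$\frac{\delta^{1/2}\|v\|_2}{\sqrt{\eta_s\eta_t}},\qquad\delta\,\|[G,F]\|_{\rm HS}\|\partial G\|_{\rm HS},\qquad\frac\delta{\eta_s}\|v\|_2\,\langle f,(1-\mathsf S_s)f\rangle^{1/2}.$$
By (B.2), each is $O(\eta_s^{-1}(\delta\rho_*/\eta_t)^{1/2})$.

The martingale is orthogonal to $\mathbf 1$. On $\mathbf 1^\perp$ we have $U^2\lesssim1+\eta_s^2\eta_t^{-1}\mathsf S^2\mathsf L^{-1}$. We treat these two terms as in Step 1. The total rate is at most
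$$C\Big(\delta^2+\frac{\eta_s^2}{\eta_t}\cdot\frac{\delta^{11}}{\eta_s}\Big)\|\partial G\|_{\rm HS}^2.$$
Its integral is $O(\delta^2\rho_*/\eta_t)$. ∎

First take $J=1$, $t_0=0$ and $\rho_*=CN$ with $C$ large. Then $\rho_0=Nm^2$ and $v_0=\bar zum\,\sigma$. Also $U_{0,t}\sigma=\sigma/(1+tu_-)$ and $\mathsf S_t\sigma=-\sigma$. By Lemma 16 and (B.3), w.o.p. the threshold $\rho_*$ is not reached, and
$$\frac{\rho_1}N=m^2+2|z|^2u^2m^2\int_0^1\frac{dt}{(1+tu_-)^2}+O_\prec(\delta^{1/2})=1+O(\eta_1)+O_\prec(\delta^{1/2}).$$
In the last step we used $u=1+O(\eta_1)$ and $1+u_-=2m^2+O(\eta_1)$. This proves the first claim.

Next we apply Itô's formula to $\operatorname{Tr}(gh)^2$, which starts at $Nm^4$. We use that $\rho\lesssim N$ at all times. The terms $\mathcal R_g,\mathcal R_h$ contribute $O(\delta N^2/\eta)$ to the drift. The term with two factors $dg$ is
$$2\sum_{x,y}(S_t)_{xy}(ghg)_{yy}(R^*hR)_{xx}\lesssim\delta\rho\cdot\rho/\eta,$$
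where $S_t$ is the variance rate of $X_t$. The term with two factors $dh$ is similar.

The mixed terms pair $v$ with the diagonal of $Rghg$ or of $hghR$. These diagonals have $\ell^2$ norm at most
$$C(\rho/\eta)^{1/2}\|g^{1/2}hg^{1/2}\|\lesssim(N/\eta)^{1/2}\min(N,\eta^{-2}).$$
By Lemma 16, $\|v\|_2\prec\sqrt N+(\delta N/\eta)^{1/2}$. So the mixed terms are $\prec(N^{7/4}+\delta^{1/2}N^2)/\eta$. By (A.9), the martingale has rate $O(\delta N^4/\eta)$. This proves the second claim.

Finally take $t_0=1-\theta$, $J=Y_{t_0}=A$ and $\rho_*=CN\theta$. At time $t_0$ we have $\rho\le\eta\operatorname{Tr}g\lesssim N\eta_{t_0}\lesssim N\theta$. By (B.2), $\|v_{t_0}\|_2^2\lesssim N$. Moreover $v\perp\mathbf 1$, and $U_{t_0,t}$ is bounded on $\mathbf 1^\perp$ because $\eta_{t_0}$ is below the spectral gap. Hence
$$\|v_t\|_2^2\lesssim N+O_\prec(\delta\rho_*/\eta_t).$$
Integrating (B.3) over a time $\theta$ proves the last claim. ∎

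### B.2 Proof of Proposition 6

Let $q$ equal $(S_{xy}-1/N)_y$ on the $-$ block and $0$ on the $+$ block. Let $\Pi$ be the projection onto $\mathbf 1^\perp$. Put $y=\Pi Tq$ and $c=\langle a,q\rangle=-\langle w,q\rangle$. We follow the three quantities
$$\mathcal A=\langle q,Tq\rangle=\operatorname{Tr}(gQ_x)^2,\qquad\mathcal B=\eta\|y\|_2^2,\qquad\mathcal C=\frac{c^2}{N\eta}.$$
Ward's identity gives $\eta\|Tq\|_2^2=\mathcal B+\mathcal C/2$ and $\|GQG^*\|_{\rm HS}^2=\mathcal A/\eta^2$.

We consider times with $N\eta_t\le N^{\tau/2}$. There the spectral gap and (A.8) give $\|\Pi T\|\lesssim\delta^{1/2}/\eta$. The other inputs are as follows.

- By (A.10), $\|b[q]\|_2\lesssim\delta\mathcal A^{1/2}\eta^{-3/2}$, and $\mathcal N[q]$ has total rate $O(\delta^2\mathcal A/\eta^2)$.
- Since $QG^*Q=-iQ(\operatorname{Im}G)Q$, we have $|\langle q,b[q]\rangle|\lesssim\delta\mathcal A/\eta$.
- The off-diagonal blocks of $GQG$ and of $GQG^*QG$ have an outer factor $g$. By (A.9), $c$ has rate $O(\delta\mathcal A/\eta)$ and $\mathcal A$ has rate $O(\delta\mathcal A^2/\eta)$.
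- Since $w\perp\mathbf 1$, the drift of $c$ is $-\langle y,\mathsf S_tw\rangle=O(\delta\sqrt N\|y\|_2)$.

Measure time by $-\log\eta_t$, and let $\mathcal T=\mathcal A+\mathcal B+\mathcal C$. By (A.2) and (A.3), the drifts of $\mathcal A,\mathcal B,\mathcal C$ are at most
$$\frac{\mathcal B+\mathcal C/2}m+O(\delta\mathcal T),\qquad-\mathcal B+O(\delta^{1/2}\mathcal T),\qquad\mathcal C+O(\delta\mathcal T).\tag{B.4}$$
All three martingale parts have rate $O(\delta\mathcal T^2)$. In the logarithms below, the martingale terms are therefore $O(1)$ w.o.p.

First let $N\eta_t$ decrease from $N^{\tau/2}$ to $n_1=N^{\tau/40}$. Proposition 14 with $\nu=\tau/2$ gives $\mathcal A+\mathcal B\lesssim N^{-\tau/20}$ at the start. With $\nu=\tau/40$ it gives $c^2\lesssim N^{-\tau/400}$ throughout.

Put $a_1=N^{-\tau/400}/n_1$, so that $a_1\ge N^{-\tau/20}$. By (B.4), the drift of $\log(\mathcal A+\mathcal B/m+a_1)$ is at most $O(n_1/(N\eta_t)+\delta^{1/2})$. Its integral is bounded. Hence $\mathcal T\lesssim a_1$ w.o.p. when $N\eta_t=n_1$.

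From then on, consider
$$\log\big(\mathcal A+\mathcal B/m+\mathcal C\log N+a_1\big).$$
By (B.4), its drift is at most $1+O(1/\log N)$. At time $1$ we conclude that, w.o.p.,
$$\mathcal A\lesssim a_1\log N\cdot\frac{n_1}{N\eta_1}\le N^{-\tau/400}\log N.\qquad∎$$
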